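\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\baselineskip=16pt

\title[Transitive operators at every commuting distance]
{Transitive operators occur at every commuting distance
allowed by Lomonosov's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The commuting distance from an operator to the compact operators is the
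least number of steps in a chain of non-scalar operators, each commuting
with the next, that leads from it to a compact operator. For an operator
without invariant subspaces on a complex Banach space this distance is at
least $3$ by Lomonosov's theorem, and Troitsky showed that the value $3$
occurs on $\ell_1$. We prove that each of the values $3,4,\dots,\infty$
occurs on Hilbert space, on every $\ell_p$ and $L_p$ with
$1\le p<\infty$, and on $c_0$. In particular, this answers a question of
Szczepanski.
\end{abstract}

\maketitle

The scalar field $\F$ is $\mathbb R$ or $\mathbb C$, and ``operator''
means bounded linear operator. An operator on an infinite-dimensional
Banach space is \emph{transitive} if it has no non-trivial closed invariant
subspace. A \emph{chain} is a finite sequence of non-scalar operators, each
commuting with the next. We write $\ch(T)$ for the least $N$ such that
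there is a chain $T=S_0,S_1,\dots,S_N$ with $S_N$ compact, and we put
$\ch(T)=\infty$ if there is no such chain.

By the theorem of V.~Lomonosov~\cite{L}, a transitive operator on a complex
space has $\ch(T)\ge3$. Answering a question of Y.~A.~Abramovich and
C.~D.~Aliprantis, V.~G.~Troitsky~\cite{T} showed that equality holds for
the operator of C.~J.~Read~\cite{R} on $\ell_1$, because its square
commutes with a non-trivial projection. T.~Szczepanski~\cite{S} found
chains of four operators for other classes, gave a Hilbert space operator
with $\ch(T)=\infty$ (see also~\cite{ABKM}), and asked whether the finite
values $N\ge4$ occur at all~\cite[Problem~5.7]{S}. Transitivity is not
required in that example or in that question.

Transitive operators are now known to exist on Hilbert space~\cite{C,B} and
on $L_p$ for $1<p<\infty$~\cite{MG}. There are also Hilbert space examples
whose squares are not transitive~\cite{H}. These are close to Troitsky's
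situation, so we claim no priority for the single value $3$ on Hilbert
space. Our aim is to determine all the values of $\ch$ on transitive
operators.

\begin{theorem}\label{t:main}
Let $X$ be $c_0$, $\ell_p$, or $L_p[0,1]$, where $1\le p<\infty$, and let
$N\in\{3,4,\dots\}\cup\{\infty\}$. There is a transitive quasinilpotent
operator $T$ on $X$ with $\ch(T)=N$. If $N$ is finite, a shortest chain can
be chosen to end in a rank-one operator. If $N=\infty$, every non-scalar
operator commuting with $T$ has the same commutant as $T$.
\end{theorem}

Thus, on each of these complex spaces, Lomonosov's inequality $\ch(T)\ge3$
is the only restriction on $\ch(T)$ for transitive $T$.

Our mechanism for transitivity comes from the coupled-block construction
of~\cite{C}, as presented by C.~Badea~\cite{B}. From there we take the
tower of nilpotent matrices, the diagonal embedding into two coupled copies
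on which polynomials act independently, the choice of a different
polynomial in each fibre, and the device of turning an auxiliary matrix
into a multiple of a power of the main one. No result of these papers is
assumed. The main new task is to control the commutant of \emph{every}
operator that can occur in a chain starting at $T$.

Section~\ref{s:mod} contains the finite-dimensional steps, and
Section~\ref{s:tower} assembles them. In Section~\ref{s:chain} we prove
that $T$ is transitive and that $\ch(T)\le N$. In Section~\ref{s:comm} we
study commutants and show that no shorter chain exists.

\section{Nilpotent modules and their extensions}
\label{s:mod}

Fix $1\le p<\infty$ and $N$. Put $\nu=N-1$ if $N$ is finite, and $\nu=2$
otherwise. For $s\ge0$, let $\U$ be the unital algebra with generators
$x_0,\dots,x_\nu$, $y_1,\dots,y_s$ and the following relations:
\begin{itemize}
\item $x_0,x_1,y_1,\dots,y_s$ commute pairwise;
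\item $x_ix_{i+1}=x_{i+1}x_i$ for $i<\nu$, and $x_\nu^2=0$;
\item $x_1=x_2=0$ if $N=\infty$.
\end{itemize}
The $x_i$ will give the chain. The $y_i$ are auxiliary, and their number
$s$ will vary.

Let $\U_k$ be the unital subalgebra generated by $x_0,\dots,x_k$ and all
the $y_i$. Any representation of these generators satisfying the relations
among them extends to $\U$, with the other generators acting as zero. So
$\U_k$ is presented by those relations. For $k<\nu$ it is therefore the
enveloping algebra of a Lie algebra, and it has no zero divisors by the
Poincar\'e--Birkhoff--Witt theorem. The algebra $\U_1$ is commutative. We
grade $\U$ by word length. The \emph{order} of $u$ is the lowest degree
occurring in it (infinite if $u=0$), and $u(0)$ is its constant term. In
$\U_k$, $k<\nu$, the order of a product is the sum of the orders.

A \emph{module} is a finite-dimensional $\U$-module $K$ on which all
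sufficiently long words vanish. Equivalently, the generators are
simultaneously strictly triangular in some basis, so that words of length
$\dim K$ vanish. We write $u_K$ for the action of $u$, and put
\[
  \R_k(K)=\{u_K: u\in\U_k,\ u(0)=0\}.
\]

\begin{lemma}\label{l:cover}
Let $k<\nu$ and $m\ge1$, and let $V$ be a $\U_{k+1}$-invariant subspace of
a module $K$. There are a module $M$, a homomorphism $q\colon M\to K$, and
a linear map $\sigma\colon K\to M$ with $q\sigma=I$ such that
\begin{enumerate}
\item[(a)] $u\sigma v=\sigma uv$ for $u\in\U_k$ and $v\in V$;
\item[(b)] if $u\in\U_k$ has order at most $m$ and $uz=0$, then $qz\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $V$ a module by letting the generators outside $\U_{k+1}$ act as zero.
The idempotent $h(w,v)=(w-v,0)$ on $K\oplus V$ commutes with $\U_{k+1}$.
Put $d=\dim K$ and $D=dm+1$. Let $E$ be $\U_k$ modulo the elements of order
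at least $D$, with $\U_k$ acting by left multiplication. On
$M=(K\oplus V)\otimes E$, let a generator $g$ of $\U_k$ act as
$g\otimes I+h\otimes g$, and any other generator as $g\otimes I$. The
relations hold, because $x_{k+1}$ is the only other generator which has to
commute with a generator of $\U_k$. Filtering $E$ by order shows that long
words vanish.

Choose a linear projection $\rho$ of $K$ onto $V$, and put
\[
  q\bigl((w,v)\otimes u\bigr)=u(0)w,\qquad \sigma w=(w,\rho w)\otimes1.
\]
Then $q$ is a homomorphism, $q\sigma=I$, and (a) holds since $h(v,v)=0$.

Let $u$ and $z$ be as in (b). Then $u$ also annihilates
$z'=(h\otimes I)z\in K\otimes E$. Take a basis $v_1,\dots,v_d$ of $K$ such
that the generators map each $v_i$ into the span of the later ones, and
write $z'=\sum v_i\otimes u_i$. The equation $uz'=0$ has the form
\[
  uu_j+\sum_{i<j}a_{ji}u_i=0\quad\text{in }E\qquad(1\le j\le d)
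\]
with $a_{ji}\in\U_k$. By induction, $u_j$ has order at least $D-jm>0$.
Hence $qz'=0$. Finally, $q(z-z')\in V$, because $(I-h)(w,v)=(v,v)$.
\end{proof}

The next lemma is a module version of the classical fact that Hankel
matrices can carry any non-zero vector to any vector.

\begin{lemma}\label{l:hankel}
For non-zero modules $K$ and $L$ there are a surjective homomorphism
$q\colon F\to K$ and a module $J$ containing $L$ as a submodule, with the
following property. If $z_0,\dots,z_4\in F$ are not all in $\ker q$ and
$w_0,\dots,w_4\in L$, then there are $\U_1$-linear maps
$R_0,\dots,R_8\colon F\to J$ with $\sum_jR_{i+j}z_j=w_i$ for $0\le i\le4$.
\end{lemma}

\begin{proof}
Take $q\colon F\to K$ from Lemma~\ref{l:cover} with $k=1$, $V=0$, and
$m=\dim L$. Let $J$ consist of the linear maps $f\colon\U_1\to L$ which
vanish on elements of order at least $\dim F+\dim L$. Put
$(gf)(u)=g(f(u))+f(gu)$ for generators of $\U_1$, and $(gf)(u)=g(f(u))$ for
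the other generators. This makes $J$ a module, and $L$ embeds in it if $w$
is identified with $u\mapsto u(0)w$.

Regard $F^9$ as the $F$-valued polynomials in $\lambda$ of degree at most
$8$, and put $z(\lambda)=\sum z_j\lambda^j$. Suppose that
$\sum_{i=0}^4u_i\lambda^iz(\lambda)=0$ with $u_i\in\U_1$. For all but
finitely many scalars $\lambda$ we have $qz(\lambda)\ne0$. For these,
$\sum u_i\lambda^i$ has order greater than $m$, and so annihilates $L$.
Hence each $u_i$ annihilates $L$. It follows that
$\lambda^iz(\lambda)\mapsto w_i$ defines a $\U_1$-linear map on the
$\U_1$-invariant subspace $F_0$ generated by these five elements. Extend it
to a linear map $\phi\colon F^9\to L$.

Let $\U_1$ act on linear maps $F^9\to L$ by $g*\psi=\psi g-g\psi$ for
generators $g$. Words of length $\dim F+\dim L$ act as zero, so
$(Rf)(u)=(u*\phi)(f)$ defines a map $R\colon F^9\to J$. It is
$\U_1$-linear, since
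\[
  (Rgf)(u)=((gu)*\phi)(f)+g\bigl((u*\phi)(f)\bigr)=(gRf)(u).
\]
If $u(0)=0$, then $u*\phi$ vanishes on $F_0$. Thus $R=\phi$ on $F_0$, and
we take $R_l(z)=R(\lambda^lz)$.
\end{proof}

A module is \emph{normed} if it carries the $\ell_p$-norm of a chosen
basis. These norms and the associated operator norms are written
$\abs{\cdot}$, and direct sums are $\ell_p$-sums.

Let $K$ and $K'$ be normed modules, possibly with different values of $s$.
Suppose that $K'=K^r\oplus Z$ as spaces with bases, where $r\in\{1,2\}$.
Let $Q$ be the coordinate projection onto $K^r$, and identify
$(b_1,\dots,b_r)\in\R_k(K)^r$ with $b_1\oplus\dots\oplus b_r\oplus0$. We
call $K'$ an \emph{$\eps$-extension} of $K$ if
\begin{enumerate}
\item[(E1)] $\abs{(x_i)_{K'}-((x_i)_K,\dots,(x_i)_K)}\le\eps$ for every
  $i$;
\item[(E2)] there is a linear map $\Lambda\colon\R_0(K)^r\to\R_0(K')$ with
  $\abs{\Lambda c-c}\le\eps\abs c$;
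\item[(E3)] for every $k\le\nu$ and $b\in\R_k(K')$ there is
  $c\in\R_k(K)^r$ with $\abs{bQ-c}\le\eps\abs b$ and
  $\abs{Qb-c}\le\eps\abs b$.
\end{enumerate}
We regard $K$ as a subspace of $K'$ through the isometry
$v\mapsto r^{-1/p}(v,\dots,v,0)$. We say that $K$ has \emph{arbitrarily
good} extensions of some kind if it has an $\eps$-extension of that kind
for every $\eps>0$, with dimension bounded independently of $\eps$. Except
in Lemma~\ref{l:couple}, the extensions we construct have $r=1$.

Condition (E3) is the one that will control commutants. It can be enforced
by adding a direct summand.

\begin{lemma}\label{l:guard}
Let $K$ be a normed module, and let $M_j$ be normed modules on one space
$K\oplus Z$ such that $g_{M_j}\to g_K\oplus0$ for every generator $g$. Then
$K$ has arbitrarily good extensions which are module direct sums
$M_j\oplus G$. They satisfy {\rm(E1)} for the $y_i$ as well, and each
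element of $\U_0$ which annihilates $M_j$ annihilates $G$.
\end{lemma}

\begin{proof}
Let $d=\dim M_j$ and $0<\delta<1$. Put $G_k=\{u_{M_j}:u\in\U_k\}$, where
$\U_k$ acts by left multiplication and the other generators act as zero.
Give $G_k$ the norm
\[
  \abs a_\delta=\min\Bigl\{\sum_w\abs{\beta_w}\delta^{\operatorname{length}w}
  : a=\sum_w\beta_ww_{M_j}\Bigr\},
\]
where $w$ runs over the words of length less than $d$ in the generators of
$\U_k$. Then $\abs I_\delta\le1$, and the generators act with norm at most
$\delta$. Since $\dim G_k\le d^2$, passing to the $\ell_p$-norm of an
Auerbach basis changes operator norms by a factor of at most $d^2$. Use
these $\ell_p$-norms, and put $G=G_0\oplus\dots\oplus G_\nu$ and
$K'=M_j\oplus G$. The assertion on annihilators is clear.

If $\delta$ is small and $j$ is large, every $g_{K'}$ is as close to
$g_K\oplus0$ as we wish. This gives (E1). It also gives (E2): choose words
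$w$ such that the $w_K$ form a basis of $\R_0(K)$, and put
$\Lambda w_K=w_{K'}$. Fix such a $\delta$.

Let $b=u_{K'}$ with $u\in\U_k$ and $u(0)=0$. Applying $b$ to $I\in G_k$, we
get $\abs{u_{M_j}}_\delta\le d^2\abs b$. Hence
$u_{M_j}=\sum\beta_ww_{M_j}$ with
$\sum\abs{\beta_w}\le d^2\delta^{-d}\abs b$. The empty word has coefficient
zero, by strict triangularity. For $c=\sum\beta_ww_K\in\R_k(K)$ we obtain
\[
  \abs{u_{M_j}-c\oplus0}\le
  d^2\delta^{-d}\abs b\,\max_w\abs{w_{M_j}-w_K\oplus0},
\]
with the maximum over non-empty words of length less than $d$. The maximum
tends to zero as $j\to\infty$, which proves (E3).
\end{proof}

The lemma applies whenever $K$ is a quotient or a submodule of a module
$M$. Suppose that $q\colon M\to K$ is a homomorphism with a linear right
inverse $\sigma$, and identify $K$ with $\sigma K$. Take a basis
$z_1,z_2,\dots$ of $\ker q$ such that the generators map each $z_i$ into
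the span of the later ones. Let $M_j$ be $M$ with the basis of $K$ followed
by the vectors $j^iz_i$. Then $g_{M_j}\to g_K\oplus0$, and the coordinate
projection onto $K$ is the homomorphism $q$. If $K$ is a submodule,
complete its basis by $z_1,z_2,\dots$ so that the generators map $z_i$ into
the span of $K$ and the earlier ones, and use $j^{-i}z_i$. In both cases we
say that the resulting extensions $M\oplus G$ are \emph{obtained from} $M$.
The same rescaling with $K=0$ makes the generators of any module
arbitrarily small.

The next lemma plays the role of~\cite[Lemma~2.4]{B}.

\begin{lemma}\label{l:remove}
A normed module with $s\ge1$ auxiliary generators has arbitrarily good
extensions with $s-1$ auxiliary generators.
\end{lemma}

\begin{proof}
Let $d=\dim K$ and $M=K^d$. Put $q(v_0,\dots,v_{d-1})=\sum x_0^iv_i$ and
$\sigma v=(v,0,\dots,0)$. Let $x_1$ and the $y_i$ act on $M$
coordinatewise, and let $x_i$ act as $\sigma x_iq$ for $i\ge2$. For a
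scalar $c$, let $x_0$ act by
\[
  (v_0,\dots,v_{d-1})\mapsto(cy_sv_{d-1},v_0,\dots,v_{d-2}).
\]
The relations hold because $q\sigma=I$, both $q$ and $\sigma$ intertwine
the actions of $x_1$, and $\U_1$ is commutative. A triangularizing basis of
$K$ gives one of $M$, ordered first by the basis vector and then by the
coordinate. So $M$ is a module, and $x_0^d=cy_s$ on it.

For $c=0$ the map $q$ is a homomorphism. Rescale as above, and at the
$j$-th rescaling replace $c=0$ by $c_j\ne0$ so small that still
$g_{M_j}\to g_K\oplus0$. In the extensions given by Lemma~\ref{l:guard} we
have $y_s=c_j^{-1}x_0^d$. Omitting $y_s$ therefore changes none of the
algebras $\R_k$.
\end{proof}

\begin{lemma}\label{l:couple}
A normed module $K$ with $s=0$ has arbitrarily good extensions
$K'=K_-\oplus K_+\oplus Z$ with $r=2$ and the following property. If
$z\in K'$ has a non-zero $K_-$-coordinate and $w\in K_+$, then there is
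$Y\in\R_0(K')$ with $Yz=w$ and $YK'\subset\R_0(K')z$.
\end{lemma}

\begin{proof}
Let $K_-$ and $K_+$ be copies of $K$ on which a new generator $y$ acts as
$x_0$ and as $0$, respectively. Then $\R_k(K_\pm)=\R_k(K)$ and
$\R_0(K_-\oplus K_+)=\R_0(K)^2$. Apply Lemma~\ref{l:hankel} to $(K_-,K_+)$
to get $(F_1,J_1)$, and then to $(F_1,J_1)$ to get $(F,J)$. Thus
$F\to F_1\to K_-$ and $K_+\subset J_1\subset J$.

Let $F\oplus G_-$ and $J\oplus G_+$ be $\eps'$-extensions of $K_-$ and
$K_+$ obtained from $F$ and $J$. Put
\[
  K'=F^5\oplus J^5\oplus G_-\oplus G_+,
\]
with the copies of $F$ and $J$ numbered $0,\dots,4$. The copies numbered
$2$ carry the norms just chosen and contain $K_-$ and $K_+$. Norm the other
copies so that the generators have norm at most $\eps'$ on them. For small
$\eps'\le\eps/2$, conditions (E1) and (E2) follow as in
Lemma~\ref{l:guard}, using words in $x_0$ and $y$.

Let $\eta_2=\eta>0$ and $\eta_i=1$ for $i\ne2$. Consider the operators
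which map $F^5$ to $J^5$ by a matrix
\begin{equation}\label{e:hankel}
  Y=(\eta_i\eta_jR_{i+j})_{i,j=0}^4,\qquad R_l\colon F\to J\text{ linear},
\end{equation}
and vanish on the other summands. Those with $\U_1$-linear $R_l$ form a
space $\mathcal Y$. Its elements commute with $x_0,x_1,y$, and their
pairwise products vanish. Adjoin a basis of $\mathcal Y$ as further
auxiliary generators. Words containing two of them vanish, so $K'$ is still
a module.

Every $b\in\R_k(K')$ is now $b_0+Y$, where $b_0$ is the block diagonal
action of an element in the old generators, and $Y$ has the
form~\eqref{e:hankel}. Each of $0,\dots,8$ is a sum of two elements of
$\{0,1,3,4\}$, so each $R_l$ is a block of $b$. All the norms are
independent of $\eta$, and hence $\abs{YQ}$ and $\abs{QY}$ are
$O(\eta)\abs b$. The restrictions of $b_0$ to $F\oplus G_-$ and
$J\oplus G_+$ have norm at most $\abs b$. Applying (E3) to these two
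extensions and taking $\eta$ small gives (E3) for $K'$.

Finally, let $z$ and $w$ be as in the statement. The first application of
Lemma~\ref{l:hankel} gives $Y\in\mathcal Y$ with $Yz=w$ whose entries
factor as $F\to F_1\to J_1$. Its range lies in $J_1^5$. The second
application gives $J_1^5\subset\mathcal Yz$.
\end{proof}

We call such an extension a \emph{coupling}. For $w\in K$ we write
$w^+=2^{-1/p}(0,w,0)$ for its component in $K_+$.

A \emph{selector} on a normed module $K$ is a compactly supported Lipschitz
map $Y\colon K\to\R_0(K)$. We put $\Psi_Y(z)=Y(z)z$. To construct selectors
we use Whitney's spectral theorem for modules~\cite[Chapter~II, \S1]{M}:
\emph{if $O\subset\mathbb R^n$ is open, $E$ is a finite-dimensional real
space, and $\mathcal M$ is a $C^1(O)$-submodule of $C^1(O,E)$, then a
function in $C^1(O,E)$ whose first-order Taylor polynomial at each point
agrees with that of some element of $\mathcal M$ lies in the closure of
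$\mathcal M$.} The topology is that of $C^1$-convergence on compact sets.

\begin{lemma}\label{l:sel}
Let $\gamma>0$.
\begin{enumerate}
\item[(a)] If $K'$ is a coupling of $K$ and $w\in K$ is a unit vector,
  there is a selector $Y$ on $K'$ such that $\Lip\Psi_Y\le5$ and
  $\abs{\Psi_Y(v)-w^+}\le\gamma$ for all unit vectors $v\in K$.
\item[(b)] For each selector $Y$ on $K$ there is $\eps>0$ such that every
  $\eps$-extension of $K$ has a selector $Y'$ with
  \[
    \sup\abs{Y'}\le\sup\abs Y+\gamma,\qquad
    \Lip\Psi_{Y'}\le\Lip\Psi_Y+\gamma,
  \]
  and $\abs{\Psi_{Y'}(v)-\Psi_Y(v)}\le\gamma$ for all unit vectors
  $v\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $O\subset K'$ be the set of vectors with non-zero $K_-$-coordinate.
Let $\mathcal M$ consist of the maps $z\mapsto Y(z)z$ with
$Y\in C^1(O,\R_0(K'))$. For $z\in O$, Lemma~\ref{l:couple} gives
$b\in\R_0(K')$ with $bz=w^+$, and a linear map $h\mapsto b_h\in\R_0(K')$
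with $b_hz=-bh$. Then
\[
  (b+b_h)(z+h)=w^++O(\abs h^2).
\]
By Whitney's theorem there are $Y_j$ such that $Y_j(z)z\to w^+$ in
$C^1(O,K')$. Let $\Sigma$ be the unit sphere of $K\subset K'$, and put
$\chi(z)=(1-4\dist(z,\Sigma))_+$. Vectors of $\Sigma$ have $K_-$-coordinate
of norm at least $1/2$, so $\chi$ has compact support in $O$. Hence
$\Psi_{\chi Y_j}-\chi w^+$ tends to zero uniformly, and so does its
Lipschitz constant. Take $Y=\chi Y_j$ with $j$ large.

(b) For $z=(z_1,\dots,z_r,z')\in K'$ put
$Y^0(z)=(Y(r^{1/p}z_i))_{i\le r}$. The map $\Psi^0(z)=Y^0(z)z$ extends
$\Psi_Y$ and has the same supremum and Lipschitz constant. Let
$\chi(z)=\min\{1,(2-\abs z/C)_+\}$, where $C\ge1$ and
$C^{-1}\sup\abs{\Psi_Y}\le\gamma/2$. Then
$\Lip(\chi\Psi^0)\le\Lip\Psi_Y+\gamma/2$. Put $Y'=\chi\,\Lambda Y^0$. The
difference
\[
  \Psi_{Y'}(z)-\chi(z)\Psi^0(z)=\chi(z)\bigl(\Lambda Y^0(z)-Y^0(z)\bigr)z
\]
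has supremum and Lipschitz constant $O(\eps)$, with constants depending
only on $Y$ and $C$. Also $\sup\abs{Y'}\le(1+\eps)\sup\abs Y$.
\end{proof}

\section{A tower of modules and its limit}
\label{s:tower}

We construct normed modules $K_1,K_2,\dots$ such that $K_{n+1}$ is an
$\eps_n$-extension of $K_n$. Let $K_1=\ell_p^2$, with $s=0$, and let every
$x_i$ (only $x_0$ if $N=\infty$) act as $(a,b)\mapsto(0,a)$. Then repeat
the following cycle forever.
\begin{enumerate}
\item[A)] For each $k=0,\dots,\nu-1$ perform a \emph{$k$-run}, as described
  below.
\item[B)] Pass from the current module $K_n$ to a coupling $K_{n+1}$. For
  every basis vector $w$ of each of $K_1,\dots,K_n$, choose a selector on
  $K_{n+1}$ by Lemma~\ref{l:sel}(a), with $\gamma=2^{-n-1}$.
\item[C)] Apply Lemma~\ref{l:remove} until $s=0$.
\end{enumerate}
Let $n_1<n_2<\dots$ be the values of $n$ in step B.

A $k$-run starting at $n$ is the following finite sequence of steps, all
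with $r=1$. Let $\B=\F I+\R_{k+1}(K_n)$. Make it a module by letting
$\U_{k+1}$ act by left multiplication and the other generators by zero. Let
$K_{n+1}=K_n\oplus\B\oplus G$ be obtained from the module direct sum
$K_n\oplus\B$ and its projection onto $K_n$. Enumerate as $V_1,V_2,\dots$
the $\U_{k+1}$-invariant subspaces
\[
  K_n\oplus0\oplus G,\qquad 0\oplus\B\oplus G,\qquad
  \{(uv,u):u\in\B\}\oplus G,
\]
where $v$ runs over the basis of $K_n$. Suppose that an operator $b$ on
$K_{n+1}$ leaves them all invariant, and let $b'$ be its compression to
$K_n$. Then $b(0,I,0)=(0,u,*)$ for some $u\in\B$, and
$b(v,0,0)=(b'v,0,*)$. Adding gives $b'v=uv$, so $b'\in\B$. Since the
dimension is finite, there is $\gamma>0$ such that, for every $b$,
\begin{equation}\label{e:refl}
\begin{gathered}
  \dist(bv,V_i)\le2(n+1)\gamma\abs v\quad\text{for all $i$ and $v\in V_i$}\\
  \text{implies}\quad\dist(b',\B)\le n^{-2}.
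\end{gathered}
\end{equation}

The run has one further step for each $V_i$. Put $l=n+1+i$ and
$d=\dim K_{l-1}$. Inductively, the coordinate projection
$K_{l-1}\to K_{n+1}$ is a homomorphism. Apply Lemma~\ref{l:cover} with
$m=d^2$ to the preimage of $V_i$ in $K_{l-1}$, and let $K_l$ be obtained
from the resulting $M$, $q$, $\sigma$. The coordinate projection
$\Pi\colon K_l\to K_{n+1}$ is again a homomorphism. By part (a) of that
lemma,
\begin{equation}\label{e:kill}
  a^dV_i=0\qquad\text{for all }a\in\R_k(K_l).
\end{equation}
If $a=u_{K_l}\in\R_k(K_l)$, with $u\in\U_k$, and $\Pi a\ne0$, then $u$ has
order less than $d$. By part (b), $a^dz=0$ then implies $\Pi z\in V_i$.
Consequently there is $C_l>0$ such that
\begin{equation}\label{e:lower}
  \dist(\Pi z,V_i)\le\gamma\abs z+C_l\abs{a^dz}\qquad(z\in K_l)
\end{equation}
for all $a\in\R_k(K_l)$ satisfying
\begin{equation}\label{e:good}
  \abs a\le2^{l+1}l\dim K_l\qquad\text{and}\qquad\abs{\Pi a}\ge1/n.
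\end{equation}
Indeed, $\abs{a^dz}$ does not vanish on the compact set of pairs $(a,z)$
with \eqref{e:good}, $\abs z=1$, and $\dist(\Pi z,V_i)\ge\gamma$.

It remains to specify the accuracy of each step. As soon as a module $K_n$
is constructed, we choose $0<\delta_n\le2^{-n}$. At the levels $l$ just
discussed we require
\begin{equation}\label{e:delta}
  2^{d+2}C_l\delta_l\le\gamma.
\end{equation}
One more smallness condition, depending only on $n$ and $K_n$, is stated
at~\eqref{e:poly} below. Next we choose $\eps_n$ and $K_{n+1}$ so that
\[
  \eps_n':=(n+1)^2(\dim K_{n+1})^6\eps_n\le2^{-n-1}\min_{j\le n}\delta_j.
\]
This is possible because the dimensions of our extensions are bounded
independently of $\eps$. It follows that
\begin{equation}\label{e:sum}
  \sum_{j\ge n}\eps_j'\le\prod_{j\ge n}(1+\eps_j')-1\le\delta_n.
\end{equation}
We also take $\eps_n$ so small that Lemma~\ref{l:sel}(b), with
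$\gamma=2^{-n-1}$, applies to each of the finitely many selectors already
chosen on $K_n$, and we use it to carry them over to $K_{n+1}$.

Now let $\LL_n=L_p([0,1];K_n)$. Embed $\LL_n$ isometrically in $\LL_{n+1}$,
pointwise if $r=1$, and by
\[
  f\mapsto2^{-1/p}\bigl(f(\tfrac t2),f(\tfrac{t+1}2),0\bigr)
\]
if $r=2$. The image is $L_p([0,1];K_n^r)$. Hence the completion $\LL$ of
$\bigcup\LL_n$ is a countable $\ell_p$-sum of copies of $L_p[0,1]$, and so
is isometric to $L_p[0,1]$. We write $\abs\cdot$ for its norm, $Q_n$ for
the coordinate projection onto $\LL_n$, and $\mu$ for Lebesgue measure.

Identify $K_n$ with the constant functions in $\LL_n$. This agrees with our
inclusions $K_n\subset K_{n+1}$. Let $m\ge n$, and suppose that there are
$i$ couplings between $K_n$ and $K_m$. Then $K_m\cap\LL_n$ consists of the
functions which are constant on the dyadic intervals of length $2^{-i}$. We
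call these \emph{$m$-step functions}, and use the same term for functions
whose values are operators on $K_n$. In particular, $\bigcup K_m$ is dense
in $\LL$.

For an operator $a$ on $K_n$, or a step function with such values, let
$\hat a$ be $Q_n$ followed by pointwise multiplication by $a$. If $a$ is an
$m$-step function, then $\hat a=\hat c$ for an operator $c$ on $K_m$, and
$\hat aK_j\subset K_j$ for $j\ge m$. For measurable $\Omega\subset[0,1]$
put
\[
  P_{n,\Omega}\xi=\int_\Omega(Q_n\xi)(t)\,dt\in K_n,\qquad P_n=P_{n,[0,1]}.
\]
These are contractions on $\LL$, and $P_nP_m=P_{\min(n,m)}$. Moreover,
$P_m$ commutes with $\hat a$ for every $m$-step function $a$.

To treat $L_p$ and $\ell_p$ together, we pass to an approximation space of
the classical Besov type. Put $K_0=0$, $e_j(\xi)=\dist_{\LL}(\xi,K_j)$, and
\[
  \norm\xi^p=\sum_{j\ge0}\alpha_je_j(\xi)^p,\qquad
  X=\{\xi\in\LL:\norm\xi<\infty\}.
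\]
Here $\alpha_0=1$, and there are two choices for the other weights. In the
first they all vanish, so that $X=\LL$. In the second, $\alpha_{n_i}=1/i$
and the rest vanish. In either case $X$ is a Banach space and
$\abs\xi\le\norm\xi$. From now on $\norm\cdot$ always refers to $X$.

Let $W_n=(\sum_{j<n}\alpha_j)^{1/p}$, so that $1\le W_n\le n$. For
$v\in K_n$ and an operator $b$ on $K_n$, the definition gives
\begin{equation}\label{e:basic}
\begin{gathered}
  \norm v\le W_n\abs v,\qquad W_{n+1}e_n(\xi)\le\norm{\xi-v},\\
  \norm{\hat b}\le n\abs b,\qquad\norm{Q_n}\le1.
\end{gathered}
\end{equation}
The last inequality holds because $Q_nK_j\subset K_j$ for all $j$. If $v_n$
is an $\abs\cdot$-nearest point of $K_n$ to $\xi\in X$, then
$e_j(\xi-v_n)\le e_{\max(j,n)}(\xi)$. So $\norm{\xi-v_n}$ is at most
$\norm\xi$, and it tends to zero by dominated convergence.
By~\eqref{e:basic},
\[
  \norm{P_{n,\Omega}\xi-\mu(\Omega)v_n}\le W_ne_n(\xi)\le\norm{\xi-v_n}.
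\]
Therefore
\begin{equation}\label{e:P}
  \norm{P_{n,\Omega}}\le3,\quad\text{and}\quad
  P_{n,\Omega_n}\to I\text{ strongly if }\mu(\Omega_n)\to1.
\end{equation}

\begin{lemma}\label{l:lp}
For the second choice of weights, $X$ is isomorphic to $\ell_p$. If in
addition $p=1$, then $X$ is isomorphic to the dual of a space isomorphic to
$c_0$, in such a way that all the operators $\hat b$ are adjoints.
\end{lemma}

\begin{proof}
Let $m_0=0$ and $P_0=0$. For $i\ge1$ let $m_i$ be the least $m$ with
$W_m^p\ge4^i$. The sum of the $\alpha_j$ over $m_i\le j<m_{i+1}$ lies
between $4^i$ and $5\cdot4^i$. Since $e_j(\xi)$ decreases, $\norm\xi^p$ is
equivalent to $\sum4^ie_{m_i}(\xi)^p$. For $\Delta_i=P_{m_{i+1}}-P_{m_i}$
we have
\[
  \tfrac12\abs{\Delta_i\xi}\le e_{m_i}(\xi)\le\sum_{j\ge i}\abs{\Delta_j\xi}.
\]
By Minkowski's inequality, $\norm\xi^p$ is equivalent to
$\sum4^i\abs{\Delta_i\xi}^p$. Thus $X$ is isomorphic to the $\ell_p$-sum of
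the spaces $\Delta_i\LL$. These are $2$-complemented in the
finite-dimensional $\ell_p$-spaces $K_{m_{i+1}}$, so their sum is
complemented in $\ell_p$. For $p=1$, the $c_0$-sum of their duals is
likewise complemented in $c_0$. By Pe{\l}czy\'nski's theorem~\cite{P}, an
infinite-dimensional complemented subspace of $\ell_p$ or $c_0$ is
isomorphic to the whole space. Finally, $\hat b$ commutes with $P_m$ for
all large $m$. It is thus block diagonal with finite-dimensional blocks,
and hence an adjoint.
\end{proof}

\section{A chain from a transitive operator to a rank-one operator}
\label{s:chain}

By (E1), \eqref{e:sum}, and~\eqref{e:basic}, the operators
$\widehat{(x_i)_{K_n}}$ converge in norm to an operator $S_i$ on $X$, and
\[
  \norm{S_i-\widehat{(x_i)_{K_n}}}\le\delta_n.
\]
We put $T=S_0$. Suppose that $s=0$ at level $n$, and let $d=\dim K_n$. Then
$(x_0)_{K_n}^d=0$, and the lower positive powers span $\R_0(K_n)$. The
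remaining condition on $\delta_n$ is that it be so small that the last
inequality implies
\begin{equation}\label{e:poly}
  \norm{T^d}\le n^{-d}\quad\text{and}\quad
  \dist(\hat b,\F[T])\le\abs b/n\quad(b\in\R_0(K_n)).
\end{equation}
In particular, $T$ is quasinilpotent.

Since $\delta_1\le1/2$, evaluation at $(1,0)\in K_1$ shows that $T$ is
non-scalar, and so are all the $S_i$ when $N$ is finite. In that case
$S_iS_{i+1}=S_{i+1}S_i$ for $i<\nu$, and $S_\nu^2=0$. Choose a non-zero
vector $u\in\ker S_\nu$ and a non-zero functional $\phi$ vanishing on
$\ker S_\nu$, and put $S_N\xi=\phi(\xi)u$. Then $S_\nu S_N=S_NS_\nu=0$, so
$S_0,\dots,S_N$ is a chain and $\ch(T)\le N$.

\begin{proposition}\label{p:trans}
The operator $T$ is transitive.
\end{proposition}

\begin{proof}
Let $E$ be a non-zero closed invariant subspace, and take $\xi\in E$ with
$\abs\xi=1$. Write $e_j=e_j(\xi)$, and choose $\xi_j\in K_j$ with
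$\abs{\xi_j}=1$ and $\abs{\xi-\xi_j}\le2e_j$. Put
\[
  \tau_j=24e_j+2^{-j},\qquad
  \rho_n=\Bigl(\sum_j\alpha_j\tau_{\max(j,n)}^p\Bigr)^{1/p}.
\]
Then $\rho_n\to0$ by dominated convergence.

Fix a basis vector $w$ of one of the modules, and a large $n\in\{n_i\}$.
Let $w_n^+\in K_{n+1}$ be the $K_+$-component of $w$ in that coupling. We
have chosen selectors $Y_j$ on $K_j$, $j>n$, which are bounded by a common
constant $C$. The maps $\Psi_j=\Psi_{Y_j}$ satisfy $\Lip\Psi_j\le6$ and,
for $m\ge j>n$,
\begin{align*}
  \abs{\Psi_m(v)-\Psi_j(v)}&\le2^{-j}&&(v\in K_j,\ \abs v=1),\\
  \abs{\Psi_m(v)-w_n^+}&\le2^{-n}&&(v\in K_n,\ \abs v=1).
\end{align*}
Let $\zeta=\Psi_m(\xi_m)-w_n^+\in K_m$. Since $\abs{\xi_m-\xi_j}\le4e_j$
for $j\le m$, we get $\abs\zeta\le\tau_n$, and $e_j(\zeta)\le\tau_j$ for
$j>n$. Hence $\norm\zeta\le\rho_n$.

Put $b=Y_m(\xi_m)$, so that $\hat b\xi_m=\Psi_m(\xi_m)$. We have
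$e_j(\hat b(\xi-\xi_m))\le2Ce_{\max(j,m)}$ for every $j$, and so
$\norm{\hat b(\xi-\xi_m)}\le C\rho_m$. If $s=0$ at level $m$,
then~\eqref{e:poly} gives
\[
  \dist_X(w_n^+,E)\le\rho_n+C\rho_m+C\norm\xi/m.
\]
Letting $m\to\infty$, we obtain $\dist_X(w_n^+,E)\le\rho_n$.

Regarded as functions with values in the module to which $w$ belongs, the
vectors $2w_n^+-w$ are $w$ times distinct Rademacher functions, up to sign.
By Khintchine's inequality, their average over $n=n_{i+1},\dots,n_{2i}$ has
$\abs\cdot$-norm $O(i^{-1/2})$. This average lies in $K_{n_{2i}+1}$, and
$W_{n_{2i}+1}^p=O(\log i)$, so it tends to zero in $X$. Thus $w\in E$. The
vectors $w$ span a dense subspace, so $E=X$.
\end{proof}

\section{Commutants along a chain}
\label{s:comm}

Let $\A_k$ be the set of strong limits on $X$ of sequences
$\hat b_jP_{m_j}$, where $m_j\to\infty$ and $b_j\in\R_k(K_{m_j})$. Such
sequences are bounded, by the uniform boundedness principle. Clearly
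$T\in\A_0$. We will show that one step of a chain raises $k$ by at most
one.

\begin{lemma}\label{l:fibre}
Let $n\le m$, $b\in\R_k(K_m)$, and $A=\hat bP_m$. There is an $m$-step
function $a_n$ with values in $\R_k(K_n)$ such that $A_n=\hat a_nP_m$
satisfies
\[
  \norm{AQ_n-A_n}\le\delta_n\norm A,\qquad
  \norm{Q_nA-A_n}\le\delta_n\norm A.
\]
\end{lemma}

\begin{proof}
Let $n\le j<m$ and $d=\dim K_{j+1}$. Apply (E3) to an Auerbach basis of
$\R_k(K_{j+1})$, and extend linearly to a map
$\theta\colon\R_k(K_{j+1})\to\R_k(K_j)^r$. Each of the maps
$a\mapsto\theta a-aQ$ and $a\mapsto\theta a-Qa$ is a sum of at most $d^2$
terms $\phi(a)u$, where $\abs u\le\eps_j$ and $\phi$ is a functional of
norm one. Extend $\phi$ to all matrices by the Hahn--Banach theorem, and
expand in matrix units. Each of the two maps becomes a sum of at most $d^6$
terms $\kappa\,eae'$, where $\abs\kappa\le\eps_j$ and $e,e'$ are matrix
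units.

Starting from $a_m=b$, define $a_j$ by applying $\theta$ pointwise to
$a_{j+1}$ and regarding the result as a function with values in
$\R_k(K_j)$. The operators $\hat e$ and $\hat e'$ commute with $P_m$ and
have norm at most $j+1$. Hence
\[
  \norm{A_j-A_{j+1}Q_j}\le\eps_j'\norm{A_{j+1}},\qquad
  \norm{A_j-Q_jA_{j+1}}\le\eps_j'\norm{A_{j+1}}.
\]
In particular, $\norm{A_j}\le(1+\eps_j')\norm{A_{j+1}}$. Now
apply~\eqref{e:sum} to the identity
$A_n-AQ_n=\sum_{j=n}^{m-1}(A_j-A_{j+1}Q_j)Q_n$ and to its left-hand
analogue.
\end{proof}

\begin{lemma}\label{l:compact}
There is no non-zero compact operator in $\F I+\A_\nu$.
\end{lemma}

\begin{proof}
Let $n$ run over $\{n_i\}$. Let $U_n$ be $Q_n$ followed by multiplication
by $-1$ on $[0,\frac12)$ and by $1$ on $[\frac12,1]$. Then
$\norm{U_n}\le n+1$, and $U_n$ commutes with the operators $A_n$ of
Lemma~\ref{l:fibre} when $m>n$. Passing to strong limits, we get
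\[
  \norm{BU_n-U_nB}=O(n\delta_n)\to0\qquad(B\in\F I+\A_\nu).
\]

Suppose that $B$ is compact, and let $v\in\bigcup K_m$. The vectors
$U_nv/W_{n+1}$ are bounded in $X$ by~\eqref{e:basic}. Their images under
$B$ form a relatively compact set, so their $X$-distances to $K_n$ tend to
zero. By~\eqref{e:basic} again, $e_n(BU_nv)\to0$. As $U_n$ is a contraction
on $\LL$, it follows that $e_n(U_nP_nBv)\to0$. But $e_n(U_nw)\ge\abs w$ for
$w\in K_n$, by convexity. Hence $Bv=0$.
\end{proof}

\begin{proposition}\label{p:comm}
Let $k<\nu$, and let $B$ commute with a non-zero $A\in\A_k$. As $n$ runs
over the starting points of the $k$-runs, there are
$c_n\in\F I+\R_{k+1}(K_n)$ such that $\hat c_nP_n\to B$ strongly. In
particular, $B\in\F I+\A_{k+1}$.
\end{proposition}

\begin{proof}
We may assume that $\norm B\le1$ and that $A$ is the strong limit of
contractions $\hat b_jP_{m_j}$. Fix $\xi\in\bigcup K_m$ with $\abs\xi=1$
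and $A\xi\ne0$. Consider a $k$-run starting at a large $n$, and use the
notation $V_i$, $\gamma$, $l=n+1+i$, $d$, $\Pi$ of Section~\ref{s:tower}.
Choose a term $A'=\hat b_jP_m$ of the sequence, with $m=m_j$ beyond the
run, such that $\norm{A'\xi-A\xi}\le1/n$ and, for every $i$,
\begin{equation}\label{e:almost}
  \norm{((A')^dB-B(A')^d)v}\le\delta_l\norm v\qquad(v\in K_{n+1}).
\end{equation}
Let $a_l$ and $A_l$ be given by Lemma~\ref{l:fibre} for $A'$, so that
$\norm{A_l}\le2$. Since $r=1$ throughout the run, $Q_{n+1}$ acts on $\LL_l$
pointwise as $\Pi$. Let $\Omega_n$ be the set of $t$ such that $a_l(t)$
satisfies~\eqref{e:good} for every $i$.

We claim that $\mu(\Omega_n)\to1$. The norm of a matrix on $K_l$ is at most
the sum of the norms of its columns. Applying $A_l$ to the basis vectors
therefore gives $\int\abs{a_l(t)}\,dt\le2l\dim K_l$. So the first condition
in~\eqref{e:good} fails on a set of measure at most $2^{-l}$. For the
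second condition, put $f=Q_{n+1}A'\xi$. The function $\Pi a_l(t)\xi$ is
within $\delta_l\norm\xi$ of $f$ in $\LL$. It thus differs from $f(t)$ by
more than $1/n$ only on a set of measure at most $n2^{-l}\norm\xi$. The
sums of these measures over $l>n$ tend to zero. Finally,
$\abs{f-P_{n+1}A\xi}\to0$, and the constants $P_{n+1}A\xi$ have norms
tending to $\abs{A\xi}>0$. So $\abs{f(t)}\ge2/n$ outside a set whose
measure tends to zero. This proves the claim.

Next, for $j\ge1$,
\[
  (A')^{j+1}Q_l-A_l^{j+1}
  =A'\bigl((A')^jQ_l-A_l^j\bigr)+(A'Q_l-A_l)A_l^j.
\]
By induction, $\norm{(A')^dQ_l-A_l^d}\le2^d\delta_l$, and similarly
$\norm{Q_l(A')^d-A_l^d}\le2^d\delta_l$. Let $v\in V_i$. Then $A_l^dv=0$
by~\eqref{e:kill}, so $\norm{(A')^dv}\le2^d\delta_l\norm v$.
With~\eqref{e:almost}, this yields
\[
  \norm{A_l^dBv}\le\norm{(A')^dBv}+2^d\delta_l\norm v
  \le2^{d+2}\delta_l\norm v.
\]
Put $z=Q_lP_mBv$. Then $\abs z\le\norm v$, and $A_l^dBv$ is the function
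$a_l(t)^dz(t)$.

Let $b$ be the restriction of $P_{n+1,\Omega_n}P_mB$ to $K_{n+1}$, so that
$bv=\int_{\Omega_n}\Pi z(t)\,dt$. Integrating~\eqref{e:lower} over
$\Omega_n$ and using~\eqref{e:delta}, we get
\[
  \dist(bv,V_i)\le\gamma\norm v+2^{d+2}C_l\delta_l\norm v
  \le2(n+1)\gamma\abs v.
\]
By~\eqref{e:refl}, the compression of $b$ to $K_n$ is within $n^{-2}$ of
some $c_n\in\F I+\R_{k+1}(K_n)$. Therefore
\[
  \norm{P_{n,\Omega_n}P_mBP_n-\hat c_nP_n}\le3/n,
\]
and $\hat c_nP_n\to B$ strongly by~\eqref{e:P}. The scalar part of $c_n$ is
an eigenvalue of $\hat c_nP_n$, so these scalars are bounded. If $\lambda$
is a limit point of them, then $B-\lambda I\in\A_{k+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:lp}, the two choices of weights cover $L_p[0,1]$ and
$\ell_p$. We have seen that $T$ is transitive and quasinilpotent. Let
$T=B_0,B_1,\dots$ be a chain. Each $B_k$ is non-scalar, so
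Proposition~\ref{p:comm} gives inductively $B_k\in\F I+\A_k$ for $k\le\nu$.
By Lemma~\ref{l:compact}, none of these operators is compact. For finite
$N$ we conclude that $\ch(T)\ge\nu+1=N$, so the chain of
Section~\ref{s:chain} is a shortest one.

If $N=\infty$, then $\A_1=\A_0$. Every chain starting at $T$ therefore
stays in $\F I+\A_0$, and $\ch(T)=\infty$. By Proposition~\ref{p:comm} with
$k=0$, any two elements of the commutant $\{T\}'$ are strong limits of
sequences which commute term by term, so $\{T\}'$ is commutative. Also
$\A_0\subset\{T\}'$, because $\hat bP_m$ commutes with
$\widehat{(x_0)_{K_m}}$ for $b\in\R_0(K_m)$. Hence, for non-scalar
$A\in\{T\}'$,
\[
  \{T\}'\subset\{A\}'\subset\F I+\A_0\subset\{T\}'.
\]

It remains to treat $c_0$. Take $p=1$ and the second choice of weights.
Norm limits of adjoints are adjoints, so by Lemma~\ref{l:lp} we may regard
$S_0,\dots,S_\nu$ as the adjoints of operators $T_0,\dots,T_\nu$ on $c_0$.
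These satisfy the same relations. For finite $N$ they can be completed to a
chain by a rank-one operator, as before. The operator $T_0$ is
quasinilpotent. It is transitive, since the annihilator of a
$T_0$-invariant subspace is $T$-invariant. Taking adjoints preserves chains
and compactness, so $\ch(T_0)\ge\ch(T)$. The assertion on commutants
transfers as well, since two operators commute if and only if their
adjoints do.
\end{proof}

Some hypothesis on $X$ is necessary in Theorem~\ref{t:main}. On the complex
version of the space of Argyros and Haydon~\cite{AH}, every operator is a
scalar plus a compact operator, and so none is transitive. We do not know
whether the theorem holds on every separable space containing a
complemented copy of $c_0$ or of some $\ell_p$.

\end{document}
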